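\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=3.2cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand*{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\forests}{\mathcal{F}}
\newcommand{\rbar}{\bar r}
\newcommand{\gbar}{\bar\gamma}
\newcommand{\dF}{\delta_{\mathrm{Fal}}}
\DeclareMathOperator{\outdeg}{outdeg}
\DeclareMathOperator{\sd}{sd}

\begin{document}
\title{Optimal lower bounds for Zhang's invariant in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
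\subjclass[2020]{14G40, 05C05, 05C50, 11G50, 31C20}

\begin{abstract}
We prove that the best constant in Zhang's lower bound for the $\varphi$-invariant of a polarized metric graph of genus $g$ is $1/6-\Theta(1/g)$. The constant found by Cinkir tends to $1/14$. The proof expands $\varphi$ over two-component spanning forests. We also prove the analogous optimal bound for Riemann surfaces. Over function fields of characteristic zero, we deduce a slope inequality for the admissible dualizing sheaf whose limiting constant $4/3$ is sharp. Over number fields, we compare the self-intersection of this sheaf with the Faltings height, with constants independent of the genus.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Suppose $\Gamma$ is a polarized metric graph of genus $g\ge2$, such as the reduction graph of a semistable curve. For $1\le i\le g/2$, let $\ell_i$ be the total length of the bridges that split $\Gamma$ into parts of genus $i$ and $g-i$. Let $\ell_0$ be the total length of the other edges. In \cite{Zha10}, Zhang defines an invariant $\varphi(\Gamma)$ and conjectures that
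\begin{equation}\label{eq:zhang}
	\varphi(\Gamma)\;\ge\; c(g)\,\ell_0+\sum_{1\le i\le g/2}\frac{2i(g-i)}{g}\,\ell_i
\end{equation}
for some $c(g)>0$. This implies an effective Bogomolov theorem over function fields of characteristic zero, whose strength depends on $c(g)$.

The coefficients of the bridges in \eqref{eq:zhang} are exact. From now on, $c(g)$ denotes the \emph{largest} constant for which \eqref{eq:zhang} always holds. Cinkir \cite[Theorem 2.11]{Cin11} proves the conjecture, with
\begin{equation}\label{eq:cinkir}
	c(g)\;\ge\;\frac{(g-1)^2}{2g(7g+5)} .
\end{equation}
It is known that $c(2)=1/27$ and $c(3)=17/288$; see \cite{Fab09,Cin15}. To our knowledge \eqref{eq:cinkir}, which tends to $1/14$, has remained the best bound for $g\ge4$, and the limiting behavior of $c(g)$ has been open. Our main result determines it.

\begin{mainthm}\label{thm:main}
For every $g\ge2$,
\[
	\frac{(2g+1)(3g^2-2g-4)}{36\,g^2(g+5)}\;\le\; c(g)\;\le\;\frac{g(g-1)}{6(g+1)^2}.
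\]
In particular, $c(g)=\frac16-\Theta(1/g)$.
\end{mainthm}

The lower bound equals $\frac16-\frac{31+10/g+4/g^2}{36(g+5)}$, which is positive and increasing. It is $1/16$ for $g=4$ and exceeds $1/14$ for $g\ge5$, so it improves \eqref{eq:cinkir} for all $g\ge4$. We do not determine $c(g)$ exactly for any fixed $g\geq4$.

\subsection{A spanning forest formula}

Our starting point is the method that Richman, Shokrieh, and Wu \cite{RSW24} use for principal minors of tree distance matrices. They expand distance as a sum over splits, and observe that $\deg(v)-2$ sums to $\outdeg-2$ over a subtree. The potential of an equilibrium vector then becomes a sum over forests, with summands quadratic in the outdegree. Zhang's invariant has an expansion of the same kind.

\begin{mainthm}\label{thm:forest}
If $\Gamma$ has genus $g\ge2$, total length $\ell$, and underlying graph $G$, then
\[
	6g\,\varphi(\Gamma)=(g-1)\ell+\sum_{F\in\forests_2(G)}\frac{w(F)}{\kappa(G)}\Big(12\,g_1g_2+(k-2)(g+2-3k)\Big),
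\]
where $k=\outdeg(F)$, and $g_1,g_2$ are the genera of the two sides of $F$.
\end{mainthm}

The notation is explained in \S\ref{sec:graphs}. The first term produces the constant $1/6$. On a bridgeless graph, a summand can be negative only when $k>(g+2)/3$. The main new ingredient, Theorem~\ref{thm:cut}, limits the total effect of such large cuts.

\subsection{Riemann surfaces}

At an archimedean place, $\Gamma$ is replaced by a compact Riemann surface $X$, and $\varphi(X)$ is the Zhang--Kawazumi invariant. A short closed geodesic of length $l$ plays the role of an edge of length $2\pi^2/l$. Let $\Lambda(X)=\sum_j1/l_j$, where $l_j$ runs over the lengths of the simple closed hyperbolic geodesics of length at most $1/2$. Let $\dF(X)$ be the delta invariant of Faltings.

\begin{mainthm}\label{thm:surface}
Let $X$ be a compact connected Riemann surface of genus $g\ge2$.
\begin{enumerate}[(a)]
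\item For every $\eta>0$ there are $g_\eta$ and $C_\eta$ such that, if $g\ge g_\eta$, then
\[
	\varphi(X)\ge\Big(\frac{\pi^2}{3}-\eta\Big)\Lambda(X)-C_\eta\, g
	\quad\text{and}\quad
	\dF(X)\le(8+\eta)\varphi(X)+C_\eta\, g .
\]
The constants $\pi^2/3$ and $8$ are optimal.
\item There is an absolute constant $C$ such that $\max\{g,\Lambda(X),\dF(X)\}\le C\varphi(X)$.
\end{enumerate}
\end{mainthm}

\subsection{Slope inequalities}

Let $X$ be a smooth projective curve of genus $g\ge2$ with semistable reduction, over a number field or over the function field of a curve over an algebraically closed field. Let $h$ be its Faltings height, and let $\omega_a^2$ be the self-intersection of its admissible dualizing sheaf \cite{Zha93}. Over a function field, $h$ is the degree of the Hodge bundle. Over a number field, both quantities are divided by the degree of the field.

For the ordinary dualizing sheaf of a fibered surface, the inequality of Cornalba--Harris and Xiao reads $\omega^2\ge(4-4/g)h$. We find the limiting constant for $\omega_a^2$, which is the quantity that governs small points.

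\begin{mainthm}\label{thm:slope}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}[(a)]
\item Over a function field of characteristic zero, if the fibers of the minimal regular model have $N$ nodes in total, then
\[
	\omega_a^2\ge\frac{(g-1)(3g^2-2g-4)}{18\,g^2(g+5)}\,N
	\quad\text{and}\quad
	\omega_a^2\ge\Big(\frac43-\frac{C}{\sqrt g}\Big)h .
\]
The limits $1/6$ and $4/3$ of these coefficients are optimal.
\item Over a number field, $\max\{h,g\}\le C\,\omega_a^2$.
\end{enumerate}
\end{mainthm}

Over number fields, the bound $\omega_a^2\le12h+6g\log(2\pi^2)$ is known \cite[Theorem 4.14]{Yua21}. Thus $\omega_a^2$ and $\max\{h,g\}$ agree up to absolute factors, for all curves of all genera $g\ge2$.

\subsection{Related work}

Cinkir's proof of \eqref{eq:cinkir} expresses $\varphi$ through the tau constant of Baker and Rumely \cite{BR07}, and contracts edges until two vertices remain. This is implic-itly a sum over two-forests. Theorem~\ref{thm:forest} reorganizes identities from that work, from de Jong \cite{dJ18}, and from \cite{RSW23}. Wang \cite{Wan26} recently proved the Baker--Rumely conjecture that $\tau/\ell$ has a positive absolute lower bound. We do not use this result.

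Yuan \cite{Yua21} compares $\omega_a^2$ with $\max\{h,1\}$ over number fields, with constants depending on $g$. Yu, Yuan, and Zhou \cite{YYZ26} prove
\begin{equation}\label{eq:yyz}
	\varphi(X)\ge10^{-7}g^{-5/3}\max\{\mathrm{sys}(X)^{-1},1\},
\end{equation}
where $\mathrm{sys}(X)$ is the hyperbolic systole. Theorem~\ref{thm:surface} removes the power of $g$ and counts all short geodesics. We use \eqref{eq:yyz} only for the finitely many small genera in part (b).

Wilms \cite{Wil26} proves a lower bound for $\varphi(X)$ that is linear in $g$, using projections onto osculating spaces. So the bound $g\le C\varphi(X)$ is not new. Lemma~\ref{lem:linear} is a simple case of this kind of argument.

\subsection*{Structure of the paper}

In \S\ref{sec:graphs} we fix notation and prove Theorem~\ref{thm:forest}. In \S\ref{sec:cuts} we bound the outdegrees of two-forests and deduce Theorem~\ref{thm:main}. Theorem~\ref{thm:surface} is proved in \S\ref{sec:surfaces}, and Theorem~\ref{thm:slope} in \S\ref{sec:global}. The examples in \S\ref{sec:examples} give the upper bound in Theorem~\ref{thm:main} and the optimality statements.

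\section{Polarized graphs and two-forests}\label{sec:graphs}

\subsection{Zhang's invariants}

Let $G=(V,E)$ be a finite connected graph, with loops and multiple edges allowed. Each edge $e$ has endpoints $e^+,e^-$ and a length $\alpha_e>0$. Write $\Gamma$ for the resulting metric graph, and put $\ell=\sum_e\alpha_e$.

A \emph{polarization} is a function $q\colon V\to\ZZ_{\ge0}$ such that $K(v)=\deg(v)-2+2q(v)$ is nonnegative for all $v$. The \emph{genus} is $g=|E|-|V|+1+\sum_vq(v)$. The divisor $K$ has degree $2g-2$, and we assume $g\ge2$. Functions are extended linearly to divisors.

Let $\mu$ be Zhang's admissible probability measure on $\Gamma$, and let $\cG(x,y)$ be its Green function, normalized to have $\mu$-mean zero \cite{Zha93}. Put $\gamma(x)=\cG(x,x)$ and $\gbar=\int\gamma\,d\mu$. If $r$ denotes effective resistance, then
\begin{equation}\label{eq:admissible}
	\gamma(x)+\cG(x,K)=\gbar,\qquad r(x,y)=\gamma(x)+\gamma(y)-2\cG(x,y).
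\end{equation}
Zhang's invariants $\epsilon=\epsilon(\Gamma)$ and $\varphi=\varphi(\Gamma)$ are defined by
\begin{equation}\label{eq:invariants}
	\epsilon=(2g-2)\gbar+\gamma(K),\qquad 4\varphi=(10g+2)\gbar-\gamma(K)-\ell .
\end{equation}

\subsection{Two-forests and energy}

For a spanning subgraph $H$, put $w(H)=\prod_{e\notin H}\alpha_e$. Let $\kappa(G)$ be the sum of $w(T)$ over the spanning trees $T$. Let $\forests_2(G)$ be the set of \emph{two-forests}, that is, spanning forests with two components. We abbreviate $\nu(F)=w(F)/\kappa(G)$.

Given $F\in\forests_2(G)$, let $A_1,A_2$ be the vertex sets of its components. Let $k=\outdeg(F)$ be the number of edges of $G$ between them. Let $g_i$ be the genus of the subgraph of $G$ induced on $A_i$, including the contribution of $q$. Counting half-edges gives
\begin{equation}\label{eq:outdeg}
	K(A_i)\coloneqq\sum_{v\in A_i}K(v)=2g_i+k-2,\qquad g=g_1+g_2+k-1 .
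\end{equation}

By Kirchhoff's formula, $r(u,v)$ is the sum of $\nu(F)$ over the two-forests that separate $u$ from $v$. So for vectors $\sigma,\sigma'\in\RR^V$ with coordinate sum zero, the \emph{energy pairing} is
\begin{equation}\label{eq:pairing}
	\langle\sigma,\sigma'\rangle\coloneqq-\frac12\sum_{u,v}\sigma(u)\sigma'(v)\,r(u,v)=\sum_{F\in\forests_2(G)}\nu(F)\,\sigma(A_1)\,\sigma'(A_1).
\end{equation}
By Dirichlet's principle, the energy is also the value of a quadratic optimization problem:
\begin{equation}\label{eq:dirichlet}
	\langle\sigma,\sigma\rangle=\max_{f\in\RR^V}\Big(2\sum_v\sigma(v)f(v)-\sum_e\frac{(f(e^+)-f(e^-))^2}{\alpha_e}\Big).
\end{equation}

\subsection{The forest formula}

Let $\rho=K/(2g-2)$, a probability measure on $V$. Define
\begin{equation}\label{eq:z-r}
\begin{aligned}
	z&=\sum_{F}\nu(F)\,(\outdeg(F)-2),\\
	\rbar&=\sum_{u,v}\rho(u)\rho(v)\,r(u,v)=2\sum_F\nu(F)\,\rho(A_1)\rho(A_2).
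\end{aligned}
\end{equation}

\begin{prop}\label{prop:identities}
We have $z\le\ell/2$, $\epsilon=2\varphi+z$, and
\begin{equation}\label{eq:phi}
	6g\,\varphi=(g-1)\ell+6(g-1)^2\,\rbar-(5g-2)z .
\end{equation}
\end{prop}

\begin{proof}
Let $\tau=\frac14\int_\Gamma(\partial_xr(x,p))^2dx$ be the tau constant, where $p$ is any vertex. We claim that $12\tau=\ell-2z$.

Subdividing an edge does not change $\tau$, and it does not change $z$. Indeed, a two-forest omitting both halves isolates the new vertex and has outdegree $2$. The other two-forests map to two-forests of $G$, preserving outdegree and total weight. By homogeneity and continuity, we may therefore assume that $G$ has unit lengths and no loops.

Put $r_e=r(e^+,e^-)$ and $d_e=r(e^+,p)-r(e^-,p)$. The edge formula for $\tau$ \cite[\S\S2--3]{Cin14} and the two-forest identity \cite[Theorem C]{RSW23} state that
\[
	12\tau=\sum_e(1-r_e)^2+3\sum_ed_e^2,\qquad 4\sum_F\nu(F)=\sum_er_e^2+3\sum_ed_e^2 .
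\]
Subtract, and use $\sum_er_e=\sum_F\nu(F)\outdeg(F)$. This proves the claim. Since $\tau\ge0$, we get $z\le\ell/2$. The identity $12\tau=\ell+4\varphi-2\epsilon$ of de Jong \cite[Proposition 9.2]{dJ18} gives $\epsilon=2\varphi+z$.

Next, \eqref{eq:admissible} and \eqref{eq:invariants} give
\[
	(2g-2)^2\rbar=(4g-4)\gamma(K)-2\cG(K,K)=(4g-2)\epsilon-8g(g-1)\gbar .
\]
They also give $12g\gbar=\ell+\epsilon+4\varphi$. Eliminating $\gbar$ and $\epsilon$ yields \eqref{eq:phi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
By \eqref{eq:z-r}, we have $6(g-1)^2\rbar=3\sum_F\nu(F)K(A_1)K(A_2)$. By \eqref{eq:outdeg}, we have $K(A_1)K(A_2)=4g_1g_2+(k-2)(2g-k)$. Substitute these into \eqref{eq:phi}.
\end{proof}

\section{Outdegree and mean resistance}\label{sec:cuts}

\subsection{Comparison with a path}

For a function $y$ on $V$, let $\sd(y)$ be its standard deviation under $\rho$. Let $\delta_v$ be the unit mass at $v$. The next lemma uses the classical device of shorting a network along equipotentials, which turns it into a path.

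\begin{lem}\label{lem:path}
In any connected network on $V$, let $y$ be the potential of the unit current from $a$ to $b$, where $a\ne b$. Then
\[
	\langle\delta_a-\rho,\;\delta_b-\rho\rangle\;\ge\;-\sd(y)/\sqrt3 .
\]
\end{lem}

\begin{proof}
Normalize $y(b)=0$. Then $y$ takes values in $[0,R]$, where $R=y(a)=r(a,b)$. Put
\[
	P(t)=\rho\{y\le t\},\qquad \psi(s)=\int_0^s\big(P(t)-\tfrac12\big)dt,\qquad\sigma=\tfrac12(\delta_a+\delta_b)-\rho .
\]
For $0<t<R$ we have $\sigma\{y>t\}=\psi'(t)$. Hence $\sum_v\sigma(v)\psi(y(v))=\int_0^R(\psi')^2$.

Let $I_e$ be the interval between $y(e^+)$ and $y(e^-)$, so that $|I_e|/\alpha_e$ is the current in $e$. The total current across almost every level in $[0,R]$ is $1$. By Cauchy--Schwarz,
\[
	\sum_e\frac{\big(\psi(y(e^+))-\psi(y(e^-))\big)^2}{\alpha_e}\le\sum_e\frac{|I_e|}{\alpha_e}\int_{I_e}(\psi')^2=\int_0^R(\psi')^2 .
\]
Taking $f=\psi\circ y$ in \eqref{eq:dirichlet} gives $\langle\sigma,\sigma\rangle\ge\int_0^R(P-\frac12)^2$. Therefore
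\[
	\langle\delta_a-\rho,\delta_b-\rho\rangle=\langle\sigma,\sigma\rangle-\frac R4\ge-\int_0^RP(1-P)\,dt .
\]

It remains to bound the last integral by $\sd(y)/\sqrt3$, which is an inequality of Plackett \cite{Pla47}. If $Q$ is the quantile function of $y$, the integral equals $\int_0^1(2s-1)Q(s)\,ds$. Subtract the mean from $Q$, and apply Cauchy--Schwarz with $\int_0^1(2s-1)^2ds=1/3$.
\end{proof}

\subsection{The main inequality}

\begin{thm}\label{thm:cut}
Every polarized metric graph of genus $g\ge2$ satisfies
\[
	z\;\le\;(g-3)\,\rbar+\sqrt{\tfrac23\,\ell\,\rbar}\,.
\]
\end{thm}

\begin{proof}
For each edge $e$, define
\[
	X_e=\sum_{\substack{F\in\forests_2(G)\\ e\notin F}}\nu(F)\,(\delta_{e^+}-\rho)(A_1)\,(\delta_{e^-}-\rho)(A_1).
\]
We estimate $\sum_eX_e$ in two ways.

First fix $F$, and put $v_i=\rho(A_i)$. Among the edges not in $F$, at most $g_1$ lie within $A_1$, at most $g_2$ lie within $A_2$, and exactly $k$ join the two sides. So the coefficient of $\nu(F)$ in $\sum_eX_e$ is at most
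\[
	g_1v_2^2+g_2v_1^2-kv_1v_2=(g-3)v_1v_2-\tfrac12(k-2).
\]
The equality uses $v_1+v_2=1$ and $g_i=(g-1)v_i-\frac12(k-2)$, which is \eqref{eq:outdeg}. Summing over $F$ gives
\begin{equation}\label{eq:upper}
	2\sum_eX_e\le(g-3)\rbar-z .
\end{equation}

Now fix $e$, and let $y_e$ be the potential in $G$ of the unit current from $e^+$ to $e^-$. We claim that $X_e\ge-\sd(y_e)/\sqrt3$. There are three cases.
\begin{itemize}[leftmargin=*]
\item If $e$ is a loop, then $X_e\ge0$.
\item If $e$ is a bridge and one of its sides has $\rho$-mass $v$, then $X_e=-\alpha_ev(1-v)$ and $\sd(y_e)=\alpha_e\sqrt{v(1-v)}$. The claim follows from $v(1-v)\le1/4$.
\item Otherwise, put $t_e=\alpha_e\kappa(G\setminus e)/\kappa(G)$. By \eqref{eq:pairing}, $X_e$ is $t_e$ times the pairing $\langle\delta_{e^+}-\rho,\delta_{e^-}-\rho\rangle$ computed in $G\setminus e$. Also, $t_e$ is the fraction of the unit current that avoids $e$. So $y_e$ is $t_e$ times the corresponding potential in $G\setminus e$. Apply Lemma~\ref{lem:path} to $G\setminus e$.
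\end{itemize}

By reciprocity, $y_e(u)-y_e(v)$ is the voltage across $e$ when a unit current flows from $u$ to $v$. Thus $\sum_e(y_e(u)-y_e(v))^2/\alpha_e=r(u,v)$. Averaging over $\rho\otimes\rho$ gives $\sum_e\sd(y_e)^2/\alpha_e=\rbar/2$. By Cauchy--Schwarz,
\[
	2\sum_eX_e\ge-\frac2{\sqrt3}\sum_e\sd(y_e)\ge-\frac2{\sqrt3}\sqrt{\ell\,\rbar/2}.
\]
Combining this with \eqref{eq:upper} proves the theorem.
\end{proof}

\subsection{Lower bounds for \texorpdfstring{$\varphi$}{phi}}

Let $c_-(g)$ denote the lower bound in Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Insert Theorem~\ref{thm:cut} into \eqref{eq:phi}, and minimize over $\sqrt{\rbar}$:
\[
	6g\,\varphi\ge(g-1)\ell+g(g+5)\rbar-(5g-2)\sqrt{\tfrac23\ell\rbar}\ge\Big(g-1-\frac{(5g-2)^2}{6g(g+5)}\Big)\ell .
\]
This simplifies to
\begin{equation}\label{eq:phi-ell}
	\varphi\ge c_-(g)\,\ell .
\end{equation}

Suppose $e$ is a bridge with sides of genus $i$ and $g-i$. The two-forests omitting $e$ have $k=1$ and total $\nu$-weight $\alpha_e$. The others correspond to the two-forests of $G/e$, with the same values of $\nu,k,g_1,g_2$; here the values of $q$ at the merged vertices are added. By Theorem~\ref{thm:forest}, contracting $e$ lowers $\varphi$ by exactly $2i(g-i)\alpha_e/g$. Contracting all bridges and applying \eqref{eq:phi-ell} gives $c(g)\ge c_-(g)$.

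The upper bound is Example~\ref{eg:banana}.
\end{proof}

The next bound is the graph version of the estimate for $\dF$ in Theorem~\ref{thm:surface}.

\begin{prop}\label{prop:delta-graph}
There is an absolute constant $C$ such that $\ell+\epsilon\le(8+C/\sqrt g)\,\varphi$.
\end{prop}

\begin{proof}
Put $s=\sqrt{6g}$, and note that $s\le3g-1$. By \eqref{eq:phi} and Theorem~\ref{thm:cut},
\begin{align*}
	6g\varphi-(g-1-s)(\ell+z)&=s\ell+6(g-1)^2\rbar-(6g-3-s)z\\
	&\ge s\ell+\big(9g-3+s(g-3)\big)\rbar-6g\sqrt{\tfrac23\ell\rbar}\\
	&\ge s\big(\sqrt\ell-\sqrt{g\rbar}\big)^2\ge0 .
\end{align*}
Since $\ell+\epsilon=\ell+z+2\varphi$, this proves the claim for $g\ge8$, where $g-1-s>0$. For $g<8$, use $z\le\ell/2$ and \eqref{eq:phi-ell}.
\end{proof}

\section{Riemann surfaces}\label{sec:surfaces}

In this section, $X$ is a compact connected Riemann surface of genus $g\ge2$. The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants. In particular, they do not depend on $g$.

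\subsection{Outline of the proof}

We prove Theorem~\ref{thm:surface} in three steps.
\begin{enumerate}[(I)]
\item Flatten the thin collars of $X$ into cylinders of total length $\ell$, and define a substitute $\gamma(x)$ for $\cG(x,x)$, with mean $\gbar$.
\item Bound $\dF+4\varphi$ by $12g\gbar+Cg$.
\item Show that $\ell/6\le g\gbar\le\varphi$, up to small errors. As in Lemma~\ref{lem:path}, this uses functions of the potential of a current driven across an edge.
\end{enumerate}

\subsection{Green function and Bergman kernel}

Put $\Delta f=-\frac1{2\pi}(\nabla^2f)\,dA$ and $\cE(f)=\frac1{2\pi}\int|\nabla f|^2dA$. Both are conformally invariant.

Let $\omega_1,\dots,\omega_g$ be a basis of holomorphic forms, orthonormal for $\frac i2\int\omega\wedge\overline{\omega'}$. In a local coordinate $\zeta$, write $\omega_j=f_j\,d\zeta$. Set
\[
	B(x,y)=\sum_jf_j(x)\overline{f_j(y)},\qquad\beta=B(x,x)\,dA,\qquad\mu=\beta/g .
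\]
Whenever $B$ appears, $dA$ is the area element of the coordinate used.

The Arakelov Green function is the symmetric kernel with $\Delta\cG(x,\cdot)=\delta_x-\mu$ and $\int\cG(x,\cdot)\,d\mu=0$. With this sign, it tends to $+\infty$ on the diagonal. We use the standard formulas
\begin{equation}\label{eq:bergman}
\begin{gathered}
	B(x,y)=-\frac2\pi\,\partial_x\bar\partial_y\cG(x,y)\quad(x\ne y),\qquad\int|B(x,y)|^2dA(y)=B(x,x),\\
	\varphi=2\iint\cG(x,y)\,|B(x,y)|^2\,dA(x)\,dA(y).
\end{gathered}
\end{equation}
The last one is the spectral definition of $\varphi$ in \cite[Theorem 1.3.1]{Zha10}, summed over the eigenfunctions.

\begin{lem}\label{lem:linear}
We have $\varphi\ge(g-1)/2$.
\end{lem}

\begin{proof}
The matrix $P=(f_j\overline{f_k})/B(x,x)$ is a smooth field of rank-one projections on $X$. The entries of $\sigma=(P-I/g)\beta$ are measures of mass zero, and $\varphi/2=\sum_{j,k}\iint\cG\,d\sigma_{jk}\,d\overline{\sigma_{jk}}$. By Cauchy--Schwarz for the Dirichlet pairing,
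\[
	(g-1)^2=\Big|\sum_{j,k}\int\overline{P_{jk}}\,d\sigma_{jk}\Big|^2\le\frac\varphi2\sum_{j,k}\cE(P_{jk}).
\]
Now $\sum|\nabla P_{jk}|^2=\nabla^2\log B(x,x)$. This integrates to $4\pi(2g-2)$, because the canonical bundle has degree $2g-2$. Hence $\sum\cE(P_{jk})=4(g-1)$.
\end{proof}

\begin{lem}\label{lem:level}
Fix $x\in X$ and $a\in\RR$, and let $\Omega=\{\cG(x,\cdot)<a\}$. Suppose $f$ is real and harmonic on $X\setminus\{x\}$, with $p\le f\le p'$ on $\Omega$. Then
\[
	\int_\Omega(a-\cG(x,\cdot))\,|\nabla f|^2dA\le\pi\int_\Omega(p'-f)(f-p)\,d\mu .
\]
\end{lem}

\begin{proof}
By monotone convergence, we may assume that $a$ is a regular value. Put $v=a-\cG(x,\cdot)$ and $\psi=(p'-f)(f-p)$. On $\Omega$, we have $(\nabla^2v)\,dA=-2\pi\mu$ and $\nabla^2\psi=-2|\nabla f|^2$. The result follows from Green's identity
\[
	\int_\Omega(v\nabla^2\psi-\psi\nabla^2v)\,dA=\int_{\partial\Omega}\psi\,|\nabla v|\ge0.\qedhere
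\]
\end{proof}

\subsection{A metric of bounded geometry}

By the collar theorem \cite[\S4.1]{Bus92}, there are at most $3g-3$ simple closed geodesics of length $l_j\le1/2$, and they have disjoint collars. The $j$-th collar has a coordinate $\zeta=t+i\theta$, with $\theta\in\RR/2\pi\ZZ$, in which the hyperbolic metric is $\frac{l_j}{2\pi}\sec(\frac{l_jt}{2\pi})|d\zeta|$.

Let $S_t$ be the circle with parameter $t$, and let $Z_j$ be the union of the circles of length at most $1$. On $Z_j$, the parameter $t$ ranges over an interval of length $L_j=(4\pi/l_j)\arccos l_j$. Thus
\begin{equation}\label{eq:ell}
	\ell\coloneqq\sum_jL_j=2\pi^2\Lambda(X)+O(g).
\end{equation}

Replace the hyperbolic metric by $|d\zeta|/2\pi$ on each $Z_j$. This gives a continuous conformal metric $ds$, with distance function $d$. On a collar it is the maximum of a hyperbolic and a flat metric. Hence the logarithm of its conformal factor is subharmonic.

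Outside the $Z_j$, the hyperbolic injectivity radius is at least $1/4$. Within $t$-distance $\pi$ of $Z_j$, the metric $ds$ is comparable to $|d\zeta|$. Therefore every point is the center of a holomorphic chart onto the unit disc in which $ds$ is Euclidean up to a factor $C$. We call these \emph{good charts}. The mean value inequality in a good chart shows that $\beta$ has density at most $C$ with respect to the area of $ds$.

For an absolute constant $C_0$, chosen in the next lemma, define
\[
	\gamma(x)=C_0+\lim_{y\to x}\big(\cG(x,y)+\log d(x,y)\big),\qquad\gbar=\int\gamma\,d\mu .
\]

\begin{lem}\label{lem:local}
For $x\ne y$, the following hold.
\begin{enumerate}[(a)]
\item $|\nabla_x\cG(x,y)|\le C/\min\{1,d(x,y)\}$.
\item $\gamma(x)-C(1+d(x,y))\le\cG(x,y)\le\gamma(x)+\log^+(1/d(x,y))+C$.
\item If $C_0$ is large enough, then $\gamma\ge1$ and $\cE(\gamma)\le2g\gbar$.
\end{enumerate}
\end{lem}

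\begin{proof}
(a) The function $f=\cG(\cdot,y)-\cG(\cdot,y')$ has flux $2\pi$ across each regular level set. In a good chart at $x$, write $f=\operatorname{Re}\Phi$ with $\Phi$ holomorphic on a disc of radius $s\ge C^{-1}\min\{1,d(x,y),d(x,y')\}$. By Bloch's theorem, $\Phi$ maps some subdomain bijectively onto a disc of radius $C^{-1}s|\Phi'(0)|$. A vertical chord of that disc lifts to an arc of a level set, whose flux is the length of the chord. Hence $|\nabla f(x)|\le C/s$. Integrate over $y'$ against $\mu$, which has bounded density.

(b) In a good chart $\zeta$ at $x$, the function $\cG(x,\cdot)+\log|\zeta|$ has bounded Laplacian. By (a), it has bounded oscillation on $|\zeta|=1/2$. So it equals $\gamma(x)+O(1)$ on $|\zeta|\le1/2$. Outside this disc, $\cG(x,\cdot)$ is subharmonic, which gives the upper bound. For the lower bound, apply (a) along a shortest path from $x$ to $y$.

(c) Integrating the upper bound in (b) against $\mu$ shows that $\gamma-C_0$ is bounded below by an absolute constant. So we can choose $C_0$ with $\gamma\ge1$.

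In a chart with $ds=e^{\psi}|d\zeta|$, put $F(\zeta,\zeta')=\cG+\log|\zeta-\zeta'|$. Then $\gamma=C_0+F(\zeta,\zeta)+\psi$. By \eqref{eq:bergman}, the function $F(\zeta,\zeta)$ has Euclidean Laplacian $4\pi(1/g-1)B(x,x)$. Since $\psi$ is subharmonic, $\Delta\gamma\le(2g-2)\mu$. Finally $\gamma$ is Lipschitz and positive, so $\cE(\gamma)=\int\gamma\,\Delta\gamma\le(2g-2)\gbar$.
\end{proof}

\begin{lem}\label{lem:faltings}
We have $\dF+4\varphi\le12g\gbar+Cg$.
\end{lem}

\begin{proof}
Faltings \cite{Fal84} defines $\dF$ by the identity
\[
	\log\|\vartheta\|\Big(\sum_{j=1}^gx_j-y\Big)=-\frac{\dF}8+\log\|\det\omega_j(x_k)\|-\sum_j\cG(x_j,y)+\sum_{j<k}\cG(x_j,x_k).
\]
Here $\|\vartheta\|$ is the norm of the theta function on $\mathrm{Pic}^{g-1}(X)$. Forms carry the Arakelov norm $\|d\zeta\|=e^{F(\zeta,\zeta)}$, with $F$ as in the previous proof.

Integrate against $\mu$ in $y$, and against the probability measure $|\det f_j(x_k)|^2/g!$ on $X^g$. The latter pushes forward to Haar measure on $\mathrm{Pic}^g(X)$. Its one-point and two-point intensities are $\beta$ and $\beta\otimes\beta-|B|^2$. If $\Theta$ and $M$ denote the means of $\log\|\vartheta\|$ and $\log\|\det\omega_j(x_k)\|$, we obtain
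\[
	\Theta=-\dF/8+M-\varphi/4 .
\]
Wilms \cite[Theorem 1.1]{Wil17} proves that $\dF=-24\Theta+2\varphi-8g\log2\pi$. Hence $\dF+4\varphi=12M+4g\log2\pi$.

Since $\beta$ has bounded density, $\sum_j\|\omega_j(x)\|^2\le Ce^{2\gamma(x)}$. Hadamard's inequality now gives $M\le g\gbar+Cg$.
\end{proof}

\subsection{Currents across a cylinder}

Fix a parameter $R\ge10$. The constants below do not depend on $R$. Call a circle $S_t\subset Z_j$, and each of its points, \emph{deep} if the band $A_t=\{|t'-t|\le R\}$ lies in $Z_j$. We use the following consequence of the Laurent expansion.
\begin{quote}
$(*)$ A holomorphic function that is $O(1)$ on $|t'-t|\le R-1$ differs on $S_t$ from its mean over $S_t$ by $O(e^{-R})$.
\end{quote}

Let $\lambda_t$ be the uniform probability measure on $S_t$. Define
\[
	u(t)=\iint\cG\,d\lambda_t\,d\lambda_t,\quad n(t)=\int_{S_t}B(x,x)\,d\theta,\quad H_t(y)=\partial_t\int\cG(x,y)\,d\lambda_t(x).
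\]
The function $H_t$ is harmonic off $S_t$ and has $\mu$-mean zero. The number $u(t)\ge0$ is the energy of $\lambda_t-\mu$.

\begin{lem}\label{lem:cylinder}
For deep $S_t$, define $m=m(t)$ by $u'(t)=1-2m$. Then:
\begin{enumerate}[(a)]
\item $-m-Ce^{-R}\le H_t\le1-m+Ce^{-R}$. In particular, $m$ and $H_t$ are $O(1)$.
\item $|u''(t)|\le2n(t)$, and $u(t)=\gamma(x)+O(1)$ for all $x\in S_t$.
\item $m(1-m)\le n(t)u(t)+2\int|H_t|\,d\mu+Ce^{-R}$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\cG+\log|e^\zeta-e^{\zeta'}|$ is smooth on $Z_j\times Z_j$. The mean of the logarithm over $\theta$ is $\max\{t,t'\}$. It follows that $H_t$ jumps up by $1$ as $t'$ increases through $t$, and that $dH_t$ extends to a harmonic form $\xi$ on $X$. Put $b=\frac1{2\pi}\int|\xi|^2dA$.

Green's identity on $X\setminus S_t$ gives $\int_{S_t}\partial_{t'}H_t\,d\theta'=-2\pi b$. The flux is the same through every circle of $Z_j$, so $\int_{S_{t'}}|\xi|^2d\theta'\ge2\pi b^2$ for each of them. Integrating over $t'$ gives $b\le1/L_j\le1$. Also, $|\xi|^2dA$ is the area form of the holomorphic form $\xi+i{*\xi}$, so $|\xi|^2dA\le2\pi b\,\beta$. This gives $b\le n(t)$.

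Write $\iint\cG\,d\lambda_t\,d\lambda_{t'}=U(t,t')-\max\{t,t'\}$, where $U$ is smooth and symmetric. At $t'=t$ we have
\[
	\partial_tU=1-m,\qquad\partial_t^2U=n(t)/g,\qquad\partial_t\partial_{t'}U=-b .
\]

(a) By the first of these formulas, the boundary values of $H_t$ on the two sides of $S_t$ have means $-m$ and $1-m$. Since $b\le1$, the form $\xi$ is $O(1)$ on $|t'-t|\le R-1$. By $(*)$, $\partial_{\theta'}H_t=O(e^{-R})$ on $S_t$. So the boundary values are within $O(e^{-R})$ of their means, and the maximum principle gives the inequalities. The last assertion follows from $\int H_t\,d\mu=0$.

(b) We have $u''=2n(t)/g-2b$, which gives the first claim. By Lemma~\ref{lem:local}(b) and the symmetry of $\cG$, we have $\gamma(x)=\gamma(y)+O(1)$ when $1/4\le d(x,y)\le1$. Comparing two points of $S_t$ with a third shows that $\gamma$ has bounded oscillation on $S_t$. Now integrate Lemma~\ref{lem:local}(b) over $S_t\times S_t$.

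(c) We may assume $0<m<1$. Let $\psi$ be the $1$-periodic function that vanishes at $-m$, has slope $1-m$ on $[-m,0]$, and has slope $-m$ on $[0,1-m]$. It is $1$-Lipschitz, and $\psi(0)=\int_0^1(\psi')^2=m(1-m)$.

The map $H_t\colon X\to\RR/\ZZ$ is harmonic, so $\int\chi''(H_t)|\xi|^2dA=0$ for every smooth periodic $\chi$. Thus $|\xi|^2dA$ pushes forward to a multiple of Lebesgue measure, and $\cE(\psi\circ H_t)=b\,m(1-m)$.

We have $\psi\circ H_t\ge m(1-m)-|H_t|$ on $X\setminus S_t$, and $\psi\circ H_t=O(e^{-R})$ on $S_t$. By Cauchy--Schwarz,
\begin{align*}
	m(1-m)-\int|H_t|\,d\mu-Ce^{-R}&\le\int\psi\circ H_t\,d(\mu-\lambda_t)\\
	&\le\sqrt{b\,m(1-m)\,u(t)}\le\tfrac12\big(b\,u(t)+m(1-m)\big).
\end{align*}
Rearrange, and use $b\le n(t)$.
\end{proof}

Let $\int_D dt$ denote integration over the deep parameters of all the cylinders, and put $W=\int_Dm(1-m)\,dt$.

\begin{prop}\label{prop:three}
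We have
\begin{align}
	2g\gbar&\le\varphi+W+Ce^{-R}\ell+CRg,\label{eq:one}\\
	W&\le g\gbar+C\sqrt{\ell\gbar}+Ce^{-R}\ell+Cg,\label{eq:two}\\
	\ell&\le4W+2g\gbar+CRg.\label{eq:three}
\end{align}
\end{prop}

\begin{proof}
\emph{Proof of \eqref{eq:one}.} For $x\in X$, put $a=\gamma(x)-CR$ and $\Omega=\{\cG(x,\cdot)<a\}$. By Lemma~\ref{lem:local}(b), we can choose the constant so that $\Omega$ avoids the unit ball about $x$, and also avoids $A_t$ when $x\in S_t$ is deep. Define
\[
	J(x)=\int_\Omega(a-\cG(x,y))\,|B(x,y)|^2dA(y).
\]
By \eqref{eq:bergman},
\begin{equation}\label{eq:J}
	\varphi/2\ge g\gbar-CRg-\int J\,dA .
\end{equation}

Let $y_1,y_2$ be the two real partial derivatives of $\cG(x,\cdot)$ with respect to the coordinate of $x$. They are harmonic off $x$, and \eqref{eq:bergman} gives $|B(x,\cdot)|\le(|\nabla y_1|+|\nabla y_2|)/2\pi$. By Minkowski's inequality and Lemma~\ref{lem:level},
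\[
	J(x)\le\frac{(\sqrt{\Psi_1}+\sqrt{\Psi_2})^2}{4\pi},\qquad\Psi_i=\int_\Omega(p_i'-y_i)(y_i-p_i)\,d\mu,
\]
whenever $p_i\le y_i\le p_i'$ on $\Omega$. In a good chart at $x$, Lemma~\ref{lem:local}(a) gives $y_i=O(1)$ on $\Omega$, so $J(x)=O(1)$. The points that are not deep have area $O(Rg)$. They contribute $O(Rg)$ to $\int J\,dA$.

Now suppose $x\in S_t$ is deep, and use the coordinate $t+i\theta$. For $v,v'\notin A_t$, the function $\partial_\zeta(\cG(\cdot,v)-\cG(\cdot,v'))$ is holomorphic on $A_t$. By Lemma~\ref{lem:local}(a), we may apply $(*)$ to it. This gives
\[
	y_1(v)-y_1(v')=H_t(v)-H_t(v')+O(e^{-R}),\qquad y_2(v)-y_2(v')=O(e^{-R}).
\]
After subtracting constants, we therefore have $y_1=H_t+O(e^{-R})$ and $y_2=O(e^{-R})$ on $\Omega$. So we can take $\Psi_2=O(e^{-2R})$. By Lemma~\ref{lem:cylinder}(a), we can take
\[
	\Psi_1\le\int_X\big((1-m-H_t)(H_t+m)+Ce^{-R}\big)\,d\mu\le m(1-m)+Ce^{-R}.
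\]
Here $C$ is chosen to make the integrand nonnegative on all of $X$, and the last step uses $\int H_t\,d\mu=0$. Thus $\int_{S_t}J\,d\theta\le\frac12m(1-m)+Ce^{-R}$. Substituting into \eqref{eq:J} gives \eqref{eq:one}.

\emph{Proof of \eqref{eq:two}.} By Lemma~\ref{lem:cylinder}(b), we have $\int_Dnu\,dt\le\int(\gamma+C)\,d\beta=g\gbar+Cg$. In view of Lemma~\ref{lem:cylinder}(c) and Cauchy--Schwarz, it suffices to show that
\[
	\int_DH_t(y)^2\,dt\le C\gamma(y)\qquad\text{for each }y\in X .
\]
The deep circles that meet the unit ball about $y$ have parameters in a set of measure $O(1)$. They contribute $O(1)$. On the other deep circles, $\cG(\cdot,y)<a$ for $a=\gamma(y)+C$. By Cauchy--Schwarz on each circle, these contribute at most
\[
	\cE\big(\min\{\cG(\cdot,y),a\}\big)=\int\min\{\cG(\cdot,y),a\}\,d(\delta_y-\mu)=a+\int(\cG(\cdot,y)-a)_+\,d\mu .
\]
This is at most $\gamma(y)+C$ by Lemma~\ref{lem:local}(b). Since $\gamma\ge1$, the claim follows.

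\emph{Proof of \eqref{eq:three}.} Put $\tilde\gamma(t)=\int\gamma\,d\lambda_t$, so that $\cE(\gamma)\ge\int_D(\tilde\gamma')^2dt$. We have
\[
	\int_D(\tilde\gamma')^2\,dt\ge\int_D(u')^2\,dt+2\int_D(\tilde\gamma-u)'\,u'\,dt .
\]
Integrate the last term by parts on each of the at most $3g-3$ intervals. By Lemma~\ref{lem:cylinder}, both $\tilde\gamma-u$ and $u'$ are $O(1)$, and $\int_D|u''|\,dt\le2g$. So this term is $O(g)$. Finally, $(u')^2=1-4m(1-m)$ and $\int_Ddt\ge\ell-6Rg$. Lemma~\ref{lem:local}(c) now gives \eqref{eq:three}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:surface}}

Put $\varepsilon=e^{-R}+g^{-1/2}$, and note that $\sqrt{\ell\gbar}\le(\ell+g\gbar)/\sqrt g$. Substituting \eqref{eq:two} into \eqref{eq:one} and \eqref{eq:three} gives
\[
	g\gbar\le\varphi+C\varepsilon(\ell+g\gbar)+CRg,\qquad\ell\le6g\gbar+C\varepsilon(\ell+g\gbar)+CRg .
\]
If $\varepsilon$ is below a suitable absolute constant, these imply $\ell+g\gbar\le14\varphi+CRg$. Therefore
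\[
	g\gbar\le(1+C\varepsilon)\varphi+CRg,\qquad\ell\le(6+C\varepsilon)\varphi+CRg .
\]
Choose $R$ and $g_\eta$ large in terms of $\eta$. The inequalities in part (a) follow from \eqref{eq:ell} and Lemma~\ref{lem:faltings}. Optimality is shown in Example~\ref{eg:pinch}.

Let $g_0$ be the threshold in part (a) for $\eta=1$. For $g\ge g_0$, part (b) follows from part (a) and Lemma~\ref{lem:linear}. For $g<g_0$, the bound \eqref{eq:yyz} gives $\Lambda(X)+\ell\le C\varphi$. Since $W\le\ell/4$, inequality \eqref{eq:one} with $R=10$ and Lemma~\ref{lem:linear} give $g\gbar\le C\varphi$. Lemma~\ref{lem:faltings} completes the proof.\qed

\section{Slope inequalities}\label{sec:global}

Let $X$ be a curve as in Theorem~\ref{thm:slope}. At a finite place $v$, write $\ell_v,\epsilon_v,\varphi_v$ for the invariants of its reduction graph.

Sums over places are weighted as follows. Over a function field, each place has weight $1$. Over a number field of degree $d$, a finite place has weight $(\log\mathrm Nv)/d$, and each complex embedding $\sigma$ has weight $1/d$.

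Put $\Phi=\sum_v\varphi_v+\sum_\sigma\varphi(X_\sigma)$. We recall three results.
\begin{itemize}[leftmargin=*]
\item The Noether formula \cite{Fal84,MB89} and Zhang's identity $\omega^2=\omega_a^2+\sum_v\epsilon_v$ \cite{Zha93} give
\begin{equation}\label{eq:noether}
	12h=\omega_a^2+\sum_v(\ell_v+\epsilon_v)+\sum_\sigma\big(\dF(X_\sigma)-4g\log2\pi\big).
\end{equation}
Other common normalizations of $h$ over number fields differ by $O(g)$, which does not affect Theorem~\ref{thm:slope}.
\item Over a function field of characteristic zero, $\omega_a^2\ge\frac{2g-2}{2g+1}\Phi$ \cite[\S1.4]{Zha10}.
\item Over a number field, $\omega_a^2\ge\frac{g-1}{2g+1}\Phi$ \cite[Theorem 1.2]{Wil22}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:slope}]
(a) We have $N=\sum_v\ell_v$. So \eqref{eq:phi-ell} gives $\omega_a^2\ge\frac{2g-2}{2g+1}c_-(g)N$, which is the first inequality. By \eqref{eq:noether} and Proposition~\ref{prop:delta-graph},
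\[
	12h\le\omega_a^2+\Big(8+\frac C{\sqrt g}\Big)\frac{2g+1}{2g-2}\,\omega_a^2=\big(9+O(g^{-1/2})\big)\,\omega_a^2 .
\]
This gives the second inequality, since $h\ge0$. Optimality is shown in Example~\ref{eg:pencil}.

(b) Every $\varphi_v$ is nonnegative, so Lemma~\ref{lem:linear} gives $\Phi\ge(g-1)/2$. By \eqref{eq:noether}, Proposition~\ref{prop:delta-graph}, and Theorem~\ref{thm:surface}(b), we have $12h\le\omega_a^2+C\Phi$. Finally, $\Phi\le5\omega_a^2$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{eg}\label{eg:banana}
Let $G$ consist of two vertices joined by $g+1$ edges of unit length, with $q=0$. There is one two-forest. It has $\nu(F)=1/(g+1)$, $k=g+1$, and $g_1=g_2=0$. By Theorem~\ref{thm:forest},
\[
	6g\,\varphi=(g-1)(g+1)-\frac{(g-1)(2g+1)}{g+1},\qquad\text{so}\qquad\frac\varphi\ell=\frac{g(g-1)}{6(g+1)^2}.
\]
This is the upper bound in Theorem~\ref{thm:main}. For $g=2$ it is the optimal value $1/27$.
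\end{eg}

\begin{eg}
Other graphs do better in small genus. We take unit lengths and $q=0$. In both graphs below, every two-forest has $g_1g_2=0$.

The complete graph $K_4$ has genus $3$ and $16$ spanning trees. It has $12$ two-forests of outdegree three and $3$ of outdegree four. Hence $18\varphi=12-(12\cdot4+3\cdot14)/16$. This recovers $\varphi/\ell=17/288$.

The complete bipartite graph $K_{3,3}$ has genus $4$ and $81$ spanning trees. It has $72$, $36$, and $9$ two-forests of outdegree three, four, and five. Hence
\[
	24\varphi=27-\frac{72\cdot3+36\cdot12+9\cdot27}{81}=16 .
\]
Therefore $1/16\le c(4)\le2/27$. The lower bound from \eqref{eq:cinkir} is $3/88$.
\end{eg}

\begin{eg}\label{eg:pinch}
Fix $g$, and let $X$ degenerate to an irreducible curve with one node. One geodesic has length $l\to0$. By de Jong \cite{dJ14} and Wentworth \cite{Wen91},
\[
	\varphi(X)\sim\frac{g-1}{6g}\cdot\frac{2\pi^2}l,\qquad\dF(X)\sim\frac{4g-1}{3g}\cdot\frac{2\pi^2}l .
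\]
Thus $\varphi/\Lambda\to\frac{g-1}g\cdot\frac{\pi^2}3$ and $\dF/\varphi\to\frac{8g-2}{g-1}$. So in Theorem~\ref{thm:surface}(a), the constant $\pi^2/3$ cannot be raised and $8$ cannot be lowered.
\end{eg}

\begin{eg}\label{eg:pencil}
Take a general pencil of curves of bidegree $(2,g+1)$ on $\PP^1\times\PP^1$, and blow up its $4g+4$ base points. The resulting family of genus $g$ has
\[
	h=g,\qquad\omega^2=4g-4,\qquad N=8g+4 .
\]
Each singular fiber is irreducible with one node. Its reduction graph is a single loop, which has no two-forests. By Proposition~\ref{prop:identities}, $\epsilon_v=2\varphi_v=(g-1)/3g$. Hence $\omega_a^2=4(g-1)^2/3g$, and
\[
	\frac{\omega_a^2}N=\frac{(g-1)^2}{3g(2g+1)}\longrightarrow\frac16,\qquad\frac{\omega_a^2}h=\frac{4(g-1)^2}{3g^2}\longrightarrow\frac43 .
\]
\end{eg}

\end{document}
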